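\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}
\allowdisplaybreaks

\title{\textbf{Sharp annealed Calder\'on-Zygmund estimates\\ for arbitrary stationary coefficients}}
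\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove annealed Calder\'on-Zygmund estimates for uniformly elliptic systems whose random coefficients are only assumed to be stationary. No mixing, ergodicity or smoothness is required. On $\R^d$, and on $C^1$ domains for symmetric coefficients, the operator $\nabla(-\nabla\cdot a\nabla)^{-1}\nabla\cdot$ maps $L^q_x(L^{\bar p}_{\langle\cdot\rangle})$ into $L^q_x(L^p_{\langle\cdot\rangle})$ for every such ensemble if and only if $p\le 2\le\bar p$ and $1/p-1/\bar p\ge|1/q-1/2|$. Here $1<q<\infty$ is arbitrary. In particular, for deterministic data the root mean square of the gradient obeys the classical $L^q$ estimate for all $q$. We also obtain estimates with $A_q$ weights, estimates on Lipschitz domains, and resolvent estimates. The proof rests on two facts about arbitrary measurable coefficients: a Lipschitz estimate over all scales at once, with a square-integrable constant, and a maximal inequality for solutions in nested domains.
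\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation and main results}

\noindent
Annealed Calder\'on-Zygmund estimates were introduced by Duerinckx and Otto \cite{DO}. Since the work of Josien and Otto \cite{JO} they have served as a basic tool in quantitative stochastic homogenization. They descend from the periodic estimates of Avellaneda and Lin \cite{AL91} and from the quenched large-scale estimates of \cite{AD,AKM,GNO}. Wang and Xu \cite{WX1,WX2} carried them over to Lipschitz and $C^1$ domains; see \cite{DFG} for correlated Gaussian fields and \cite{GX} for parabolic systems.

All these results transfer regularity from the homogenized operator to the heterogeneous one, and so they need a rate of homogenization. In \cite{WX2}, for instance, the rate comes from a spectral gap inequality, the small scales are controlled by H\"older continuity of the coefficients, and the authors regard some quantified ergodicity as essential. Under ergodicity alone one has estimates for averages over balls of a random radius \cite{GNO,DO}, but nothing controls the moments of this radius. Under stationarity alone two things are known. One is the perturbative estimate of Meyers type, in which all exponents are close to $2$ (see \cite{DG} and \cite[Lemma 2.2]{WX2}). The other consists of bounds on low moments of the Green function \cite{CN,DD,CGO}. These give the size of the singular integral kernel, but not the cancellation between scales.

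In this paper we determine exactly how much of the Calder\'on-Zygmund theory follows from stationarity. It turns out that the full range $1<q<\infty$ of spatial exponents does. In the whole space, the only effect of mixing and smoothness is to reduce the loss of stochastic integrability.

Precisely, let $d\ge2$. We consider systems of $m\ge1$ equations, written in scalar notation. A \emph{coefficient field} is a measurable field $a$ of linear maps of $\R^{m\times d}$ such that, for some fixed $\lambda\in(0,1)$,
\begin{equation}\label{a:1}
\xi\cdot a(x)\xi\ge\lambda|\xi|^2,\qquad |a(x)\xi|\le\lambda^{-1}|\xi|
\qquad\text{for all }\xi\in\R^{m\times d},\ x\in\R^d .
\end{equation}
The set of coefficient fields carries the topology of $L^1_{\rm loc}$. An \emph{ensemble} is a random coefficient field, and $\langle\cdot\rangle$ denotes the expectation. It is \emph{stationary} if $a(\cdot+z)$ has the law of $a$ for every $z\in\R^d$. We study the problem
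\begin{equation}\label{pde:0}
-\nabla\cdot a\nabla u=\nabla\cdot f\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega .
\end{equation}
Here $f$ is a random field with $\langle\int_\Omega|f|^2\rangle<\infty$, which may depend on $a$ in any way, and $\nabla u$ belongs to the $L^2$-closure of $\nabla C_0^\infty(\Omega)$. For a weight $\omega$ we write
\[
\|h\|_{q,p,\omega}:=\Big(\int\langle|h|^p\rangle^{\frac qp}\,\omega\Big)^{\frac1q},
\qquad \|h\|_{q,p}:=\|h\|_{q,p,1},
\]
with the usual modification for $p=\infty$. Functions on $\Omega$ are extended by zero.

\begin{theorem}[annealed Calder\'on-Zygmund estimates]\label{thm:1}
Let the ensemble be stationary. Suppose that either $\Omega=\R^d$, or $a=a^*$ and $\Omega$ is a half-space or a bounded $C^1$ domain. Let $1<q<\infty$ and
\begin{equation}\label{range}
1\le p\le2\le\bar p\le\infty,\qquad \frac1p-\frac1{\bar p}\ \ge\ \Big|\frac1q-\frac12\Big| .
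\end{equation}
Then the solution of \eqref{pde:0} satisfies
\begin{equation}\label{A}
\|\nabla u\|_{q,p}\lesssim_{d,m,\lambda,\Omega,q,p,\bar p}\|f\|_{q,\bar p}.
\end{equation}
In particular, if $f$ is deterministic, then
\begin{equation}\label{A0}
\int_\Omega\langle|\nabla u|^2\rangle^{\frac q2}\lesssim\int_\Omega|f|^q
\end{equation}
for every $1<q<\infty$.
\end{theorem}

The constant is the same for all stationary ensembles with a given $\lambda$. Hence it does not change if $a$ is replaced by $a(\cdot/\varepsilon)$, or if $\Omega$ is dilated. Neither the range of exponents nor the symmetry hypothesis can be improved.

\begin{theorem}[optimality]\label{thm:sharp}
Let $m=1$, $1<q<\infty$ and $1\le p,\bar p\le\infty$.
\begin{enumerate}
\item[(i)] Suppose that \eqref{range} fails, and let $\Omega$ be any of the domains in Theorem \ref{thm:1}. Then there are $\lambda>0$ and a stationary symmetric ensemble for which \eqref{A} is false.
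\item[(ii)] Suppose that $1/p-1/\bar p<2|1/q-1/2|$, and let $\Omega$ be a half-space. Then there are $\lambda>0$ and a stationary non-symmetric ensemble for which \eqref{A} is false.
\end{enumerate}
In both cases the ensemble consists of the translates of one periodic field, so it is ergodic.
\end{theorem}

The next result shows that the loss of stochastic integrability can be absorbed by one square-integrable random factor which does not depend on the data. We denote by $A_q$ the Muckenhoupt class.

\begin{theorem}[weighted estimates]\label{thm:w}
Let the ensemble and $\Omega$ be as in Theorem \ref{thm:1}. Let $1<p,q<\infty$ and $\omega\in A_q$. There is a random field $\cW=\cW(a;x)\ge1$ with $\sup_x\langle\cW(x)^2\rangle\lesssim1$ such that, for every $f$,
\begin{equation}\label{B}
\int_\Omega|\cW^{-1}\nabla u|^q\omega\lesssim\int_\Omega|\cW f|^q\omega\quad\text{almost surely},
\qquad
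\|\cW^{-1}\nabla u\|_{q,p,\omega}\lesssim\|\cW f\|_{q,p,\omega}.
\end{equation}
In particular, $\|\nabla u\|_{q,1,\omega}\lesssim\|f\|_{q,\infty,\omega}$. The constants depend only on $d,m,\lambda,\Omega,p,q$ and $[\omega]_{A_q}$. If $\Omega=\R^d$, then $\cW$ is stationary and does not depend on $p,q,\omega$.
\end{theorem}

On Lipschitz domains the range of $q$ is restricted even for the Laplacian.

\begin{theorem}[Lipschitz domains]\label{thm:lip}
Let the ensemble be stationary with $a=a^*$, and let $\Omega$ be a bounded Lipschitz domain. Put $q_*=2d/(d-1)$. Then \eqref{A} holds whenever
\begin{equation}\label{range-lip}
q_*'<q<q_*,\qquad 1\le p\le 2\le\bar p\le\infty,\qquad
\Big(1-\frac2{q_*}\Big)\Big(\frac1p-\frac1{\bar p}\Big)\ge\Big|\frac1q-\frac12\Big| .
\end{equation}
In particular, \eqref{A0} holds for $q_*'<q<q_*$. If $m=1$, the same is true with some $q_*=q_*(d,\lambda,\Omega)>3$.
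\end{theorem}

For scalar equations we thus obtain \eqref{A0} for $3/2\le q\le3$ in all dimensions, and for $4/3<q<4$ in the plane. By \cite{JK}, the thresholds $3$ (for $d\ge3$) and $4$ (for $d=2$) cannot be raised in the class of all Lipschitz domains, even if $a$ is the identity.

\begin{corollary}[resolvent estimates]\label{cor:res}
Let the ensemble be stationary with $a=a^*$. Let $\theta\in(0,\pi/2)$, and let $\mu\in\mathbb C\setminus\{0\}$ satisfy $|\arg\mu|<\pi-\theta$. Let $f,g$ be square-integrable, and let $u\in H^1(\R^d)$ solve $\mu u-\nabla\cdot a\nabla u=g+\nabla\cdot f$. If $1<q<\infty$ and \eqref{range} holds, then, uniformly in $\mu$,
\[
|\mu|\,\|u\|_{q,p}+|\mu|^{\frac12}\|\nabla u\|_{q,p}\lesssim\|g\|_{q,\bar p}+|\mu|^{\frac12}\|f\|_{q,\bar p}.
\]
\end{corollary}

We add some comments on these results and on their proofs.

\begin{remark}
Under the spectral gap and smoothness assumptions of \cite{WX2}, the estimate \eqref{A} holds for all $\bar p>p>1$ and without symmetry. Theorem \ref{thm:sharp} shows that both features are lost for general ensembles. On $\R^d$, Theorem \ref{thm:w} and H\"older's inequality give back an arbitrarily small loss whenever $\cW$ has moments of all orders. Local smoothness alone does not enlarge the range \eqref{range} of uniform estimates. Indeed, an estimate on $\R^d$ that is uniform over periodic fields with $|\nabla a|\le1$ extends to all periodic fields by dilation and approximation.
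\end{remark}

\begin{remark}
The proof uses no homogenized operator. It has three parts.
\begin{enumerate}
\item[(i)] \emph{A maximal Lipschitz estimate} (Theorem \ref{thm:max}). At one given scale, the best constant in the interior Lipschitz estimate is a square-integrable function of the point. This is the content of the compactness lemma of Bella, Giunti and Otto \cite{BGO}; see also \cite{CGO}. We prove the same for the supremum over all scales. The reason is that any coefficient field behaves like a constant one on all dyadic cubes, except for a family whose total volume is bounded. To see this we combine the subadditive energy of \cite{DM,AS} with a stopping time of the kind used for the Kato problem \cite{AHLMT}. On the remaining cubes we use the compactness method of \cite{AL87} and the intrinsic excess of \cite{GNO}.
\item[(ii)] \emph{A maximal inequality for nested domains} (Lemma \ref{lem:nest}). A boundary destroys translation invariance. However, the translates of a graph domain in the vertical direction are nested. For symmetric $a$ they produce a monotone family of orthogonal projections, to which the Rademacher-Menshov decomposition applies.
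\item[(iii)] \emph{Sparse domination}, in the manner of Lerner \cite{Le} and Bernicot, Frey and Petermichl \cite{BFP}. It takes the place of Shen's real-variable argument \cite{Sh}, and it allows the random Lipschitz constant to be factored out pointwise.
\end{enumerate}
\end{remark}

\subsection{Organization of the paper}

\noindent
Section \ref{sec:2} recalls some classical estimates and proves the maximal inequality for nested domains. Section \ref{sec:3} proves the maximal Lipschitz estimate. Section \ref{sec:4} bounds the expected Lipschitz constant near the boundary. Theorems \ref{thm:1}, \ref{thm:w} and \ref{thm:lip} are proved in Section \ref{sec:5}, Corollary \ref{cor:res} in Section \ref{sec:6}, and Theorem \ref{thm:sharp} in Section \ref{sec:7}.

\subsection{Notations}

\begin{enumerate}
\item Notation for estimates. The constants in $\lesssim$ and $\sim$ are deterministic. They may depend on $d,m,\lambda,\Omega$ and on the exponents and fixed parameters of the statement at hand, but never on $a$ or on the ensemble. The conjugate exponent of $s$ is $s'$.
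\item Geometric notation. A cube $Q$ has side length $\ell(Q)$, and $\alpha Q$ is the concentric open cube of side $\alpha\ell(Q)$. We put $\delta(x):=\operatorname{dist}(x,\partial\Omega)$. The class $\cG_M$ consists of the domains $\{x_d>\varphi(x')\}$ with $\varphi:\R^{d-1}\to\R$ and $\operatorname{Lip}\varphi\le M$.
\item Notation for functions. We write $[h]_{s,E}:=(\fint_E|h|^s)^{1/s}$ and $[h]_E:=[h]_{2,E}$. The uncentered maximal operator over cubes is $\cM$, and $\cM_sh:=(\cM|h|^s)^{1/s}$. Infima of functions are essential infima, and $0/0:=0$. Finally, $a^z:=a(\cdot+z)$.
\end{enumerate}

\section{Preliminaries}\label{sec:2}

\begin{definition}
Let $D$ be a ball or a cube, and let $U$ be an open set. A function $u\in H^1(D)$ is a \emph{solution in $D$ relative to $U$} if $\nabla\cdot a\nabla u=0$ in $U\cap D$ and $\zeta u\in H_0^1(U\cap D)$ for all $\zeta\in C_0^\infty(D)$. If $U=\R^d$ we simply speak of a solution in $D$.
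\end{definition}

For fixed Dirichlet data, the solution depends continuously on $a\in L^1_{\rm loc}$ in the norm of $H^1(D)$. The suprema over solutions that we take below are therefore lower semicontinuous in $a$, and hence measurable.

We write $Tf:=\nabla u$ for the solution operator of \eqref{pde:0}. It is bounded on $L^2(\R^d)$, and its adjoint is the solution operator for $a^*$. The following estimates are classical; see \cite{Me}, \cite[Chapter 6]{GM} and \cite{Sh}.

\begin{lemma}[Meyers estimates]\label{lem:meyers}
Let $\Omega$ be $\R^d$, a domain in $\cG_1$, or a bounded Lipschitz domain. There is $\eta\in(0,1)$ such that $T$ is bounded on $L^s$ for $|s-2|\le\eta$. Moreover, let $1\le\alpha<\beta\le3$, let $P$ be a cube, and let $u$ be a solution in $\beta P$ relative to $\Omega$. Then
\begin{equation}\label{RH}
[\nabla u]_{2+\eta,\alpha P}\lesssim[\nabla u]_{1,\beta P}.
\end{equation}
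The exponent and the constants are uniform in $a$, and uniform over $\Omega\in\cG_1$.
\end{lemma}

We also use the weighted Fefferman-Stein inequality: if $1\le s<p,q<\infty$ and $\omega\in A_{q/s}$, then
\begin{equation}\label{FS}
\|\cM_sh\|_{q,p,\omega}\lesssim\|h\|_{q,p,\omega}.
\end{equation}
For $q=p$ this follows from the theorems of Muckenhoupt and Fubini, and the general case follows by extrapolation \cite[Chapter 7]{Du}.

For $N=1$, the next lemma is a form of the compactness lemma of \cite{BGO,CGO}. What matters for us is that the dependence on $N$ is only logarithmic.

\begin{lemma}[nested domains]\label{lem:nest}
Let $a=a^*$, let $Q$ be a cube, and let $1\le\alpha<\beta\le3$. Let $U_1\subset\dots\subset U_N$ be open sets. There is a function $k\ge0$ with
\[
\fint_{\alpha Q}k\lesssim_{d,m,\lambda,\alpha,\beta}\log^{2d}(2N)
\]
such that, for every $i$, every solution $u$ in $\beta Q$ relative to $U_i$ satisfies
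\begin{equation}\label{nest}
|\nabla u|^2\le k\fint_{\beta Q}\big(|\nabla u|^2+\ell(Q)^{-2}|u|^2\big)\qquad\text{a.e. in }\alpha Q .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\ell(Q)=1$ and, by repeating $U_N$, that $N=2^l$. Let $\cH:=H_0^1(\beta Q)$, with the scalar product $(v,w):=\int\nabla w\cdot a\nabla v$. Let $\Pi_i$ be the orthogonal projection onto $H_0^1(U_i\cap\beta Q)$, and let $\Pi_0:=0$. We denote by $\mathfrak S_t$ the Schatten classes \cite{Si}.

\medskip\noindent
\textbf{Step 1.} A recursion for solutions. Choose $\zeta_0,\dots,\zeta_d\in C_0^\infty(\beta Q)$, all equal to $1$ on $\alpha Q$, with $\zeta_{j-1}=1$ near the support of $\zeta_j$. Define operators $C_j$ on $\cH$ by
\[
(C_jv,w):=\int\nabla w\cdot a(v\nabla\zeta_j)-\int(w\nabla\zeta_j)\cdot a\nabla v .
\]
Let $u$ be a solution relative to $U_i$. We test its equation with $\zeta_jw$, where $w\in H_0^1(U_i\cap\beta Q)$, and find $(\zeta_ju,w)=(C_j(\zeta_{j-1}u),w)$. That is,
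\begin{equation}\label{rec}
\zeta_ju=\Pi_iC_j(\zeta_{j-1}u),\qquad j=1,\dots,d .
\end{equation}
The $n$-th singular value of the embedding $\iota:\cH\to L^2(\beta Q)$ is $\lesssim n^{-1/d}$. Since $C_j=A_j\iota+\iota^*B_j$ with operators $A_j,B_j$ of norm $\lesssim1$, we have $\|C_j\|_{\mathfrak S_{2d}}\lesssim1$.

\medskip\noindent
\textbf{Step 2.} A majorant which does not depend on $i$. For an operator $S\ge0$ on $\cH$, write $v\prec S$ if $(v,w)^2\le(Sw,w)$ for all $w\in\cH$. Then $v\prec S$ implies $C_jv\prec C_jSC_j^*$.

For each dyadic subinterval $I=(i_0,i_1]$ of $(0,2^l]$ of length at least $1$, let $\Delta_I:=\Pi_{i_1}-\Pi_{i_0}$. Put
\[
\Phi(S):=(l+1)\sum_I\Delta_IS\Delta_I .
\]
Every $\Pi_i$ is a sum of at most $l+1$ distinct $\Delta_I$. So $v\prec S$ implies
\[
(\Pi_iv,w)^2\le(l+1)\sum_I(v,\Delta_Iw)^2\le(\Phi(S)w,w),
\]
which means that $\Pi_iv\prec\Phi(S)$ for all $i$.

The $\Delta_I$ with $I$ of a fixed length are mutually orthogonal projections. The sum of $\Delta_IS\Delta_I$ over these $I$ is therefore the average of $VSV$ over the contractions $V=\sum\pm\Delta_I$. It follows that $\|\Phi(S)\|_{\mathfrak S_t}\le(l+1)^2\|S\|_{\mathfrak S_t}$ for $t\ge1$.

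\medskip\noindent
\textbf{Step 3.} Conclusion. Let $S_0:=\mathrm{Id}$ and $S_j:=\Phi(C_jS_{j-1}C_j^*)$. H\"older's inequality for Schatten norms gives $\|S_j\|_{\mathfrak S_{d/j}}\lesssim(l+1)^{2j}$. In particular, $S_d$ has an orthonormal basis of eigenvectors $e_n$, and its eigenvalues satisfy $\sum\mu_n\lesssim(l+1)^{2d}$.

Let $u$ be a solution relative to any $U_i$, normalized by $\|\zeta_0u\|_{\cH}\le1$. By \eqref{rec} and Step 2, $\zeta_du\prec S_d$. Hence $\zeta_du=\sum c_n\sqrt{\mu_n}\,e_n$ with $\sum c_n^2\le1$. By the Cauchy-Schwarz inequality, $|\nabla u|^2\le\sum\mu_n|\nabla e_n|^2$ a.e. in $\alpha Q$. We take for $k$ a constant multiple of this sum.
\end{proof}

Whenever we apply \eqref{nest}, either we may subtract a constant from $u$, or $u$ vanishes on a fixed portion of $\beta Q$. The term $|u|^2$ can then be dropped by Poincar\'e's inequality.

\begin{corollary}\label{cor:one}
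Let $a=a^*$ and let $P$ be a cube. There is a function $h_P\ge0$ with $\fint_Ph_P\lesssim1$ such that
\[
[\nabla u]_{Q}^2\le h_P(x)\,[\nabla u]^2_{3P}
\]
for all $x\in P$, all cubes $Q$ with $x\in Q\subset2P$, and all solutions $u$ in $3P$.
\end{corollary}

\begin{proof}
Let $\{\nabla u_n\}$ be an orthonormal basis, for the norm $[\,\cdot\,]_{3P}$, of the space of gradients of solutions in $3P$. Put $k_P:=\sum|\nabla u_n|^2$. Then $|\nabla u|^2\le k_P[\nabla u]_{3P}^2$ a.e., for every solution $u$.

Apply Lemma \ref{lem:nest}, with $N=1$ and $U_1=\R^d$, to all finite sums $\sum c_nu_n$ with rational $c_n$ and $\sum c_n^2\le1$. Taking the supremum in each component of the gradient, we get $k_P\lesssim k$ a.e. in $\frac52P$. By \eqref{RH},
\[
[k_P]_{1+\eta/2,2P}\le\sum_n[\nabla u_n]^2_{2+\eta,2P}\lesssim\fint_{\frac52P}k_P\lesssim1 .
\]
By the maximal theorem, $h_P:=\cM(k_P\mathbf 1_{2P})$ has the required properties.
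\end{proof}

\section{A maximal Lipschitz estimate}\label{sec:3}

For a coefficient field $a$ and $0<R\le\infty$, define
\[
W_R(a;x):=\sup\Big\{\frac{[\nabla u]_{B_r(x)}}{[\nabla u]_{B_\rho(x)}}:\ 0<r\le\rho\le R,\ \rho<\infty,\ u\text{ a solution in }B_\rho(x)\Big\},
\]
and put $W:=W_\infty$. We have $W_R\ge1$ and $W_R(a^z;x)=W_R(a;x+z)$. By Lebesgue's differentiation theorem, every solution $u$ in a cube $2P$ satisfies
\begin{equation}\label{ptw}
|\nabla u|\lesssim W\,[\nabla u]_{2P}\qquad\text{a.e. in }P .
\end{equation}

\begin{theorem}\label{thm:max}
For every coefficient field $a$ and every cube $Q_0$ with $\ell(Q_0)\ge R$,
\begin{equation}\label{max}
\fint_{Q_0}W_R^2\lesssim_{d,m,\lambda}1 .
\end{equation}
Consequently, $\langle W(x)^2\rangle\lesssim_{d,m,\lambda}1$ for every stationary ensemble.
\end{theorem}

\subsection{Reduction to symmetric coefficients}

We adjoin to $u$ a vector potential of its flux. This is a variant of the Cherkaev-Gibiansky transformation \cite{CG}.

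\begin{lemma}\label{lem:sym}
For each coefficient field $a$ there is a symmetric coefficient field $\hat a$ such that $W_R(a;x)\lesssim W_R(\hat a;x)$ for all $x$ and $R$. The size and the ellipticity of the system $\hat a$ depend only on $d,m,\lambda$.
\end{lemma}

\begin{proof}
Let $\psi=(\psi_{jk})_{j,k\le d}$ be skew-symmetric with entries in $\R^m$, and write $(\nabla\cdot\psi)_j:=\sum_k\partial_k\psi_{jk}$. Let $\hat a(x)$ be the symmetric matrix of the following quadratic form in $(\nabla u,\nabla\psi)$:
\begin{equation}\label{form}
\tfrac12|\nabla\psi|^2-|\nabla\cdot\psi|^2+6\lambda^{-3}\,\nabla u\cdot(\nabla\cdot\psi)+(2+3\lambda^{-4})\,|\nabla\cdot\psi-a\nabla u|^2 .
\end{equation}
With $e:=\nabla\cdot\psi-a\nabla u$ we have
\[
|\nabla\cdot\psi|^2\le2\lambda^{-2}|\nabla u|^2+2|e|^2,\qquad
\nabla u\cdot(\nabla\cdot\psi)\ge\tfrac\lambda2|\nabla u|^2-\tfrac1{2\lambda}|e|^2 .
\]
So \eqref{form} is at least $\frac12|\nabla\psi|^2+|\nabla u|^2$, and $\hat a$ is uniformly elliptic.

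Let $u$ be a solution for $a$ in a ball $B$. By solving a Neumann problem in $2B\setminus B$, we extend $a\nabla u$ to a divergence-free field $g$ on $\R^d$ with $\|g\|_{L^2}\lesssim\|\nabla u\|_{L^2(B)}$. Define $\psi$, with $\nabla\psi\in L^2(\R^d)$, by $\Delta\psi_{jk}=\partial_kg_j-\partial_jg_k$. Then $\nabla\cdot\psi=g$ and $\|\nabla\psi\|_{L^2}\lesssim\|g\|_{L^2}$. Moreover,
\[
\int\tfrac12\nabla\psi\cdot\nabla\chi=\int(\nabla\cdot\psi)\cdot(\nabla\cdot\chi)
\]
for all skew-symmetric test functions $\chi$.

Hence the first two terms of \eqref{form} together have zero first variation at $(u,\psi)$. The third term is a null Lagrangian. The fourth term has zero first variation because $e=0$ in $B$. Thus $(u,\psi)$ is a solution for $\hat a$ in $B$, and $[(\nabla u,\nabla\psi)]_B\lesssim[\nabla u]_B$. The lemma follows.
\end{proof}

\subsection{Excess decay on one cube}

Fix a standard mollifier $\phi\in C_0^\infty(B_1)$, and let $\phi_r:=r^{-d}\phi(\cdot/r)$. Below, $V$ denotes a field of linear maps of $\R^{m\times d}$, and $|V|$ is its Frobenius norm.

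\begin{lemma}\label{lem:decay}
For each $L\ge1$ there are an integer $j\ge2$ and a number $\kappa>0$, depending only on $d,m,\lambda,L$, with the following property. Let $a=a^*$, let $P$ be a cube, and let $V\in L^2(\R^d)$. Suppose that $V\xi$ is the gradient of a solution in $3P$ for every $\xi$, and that
\begin{equation}\label{good}
\fint_{3P}|V|^2\le L,\qquad\Big|\fint_PV-\mathrm{Id}\Big|\le\frac12,\qquad
\ell(P)\big[\nabla\phi_{\kappa\ell(P)}*(V,aV)\big]_{3P}\le\kappa .
\end{equation}
Then, for every solution $u$ in $3P$ and every dyadic subcube $P'$ of $P$ with $\ell(P')=2^{-j}\ell(P)$,
\[
\min_\xi\,[\nabla u-V\xi]_{3P'}\le\tfrac12[\nabla u]_{3P}.
\]
\end{lemma}

\begin{proof}
We may take $P$ to be the unit cube. Fix $j\ge2$, so that $4P'\subset2P$. Suppose that the conclusion fails for $a_n,V_n,u_n$, with $\kappa_n\to0$ and $[\nabla u_n]_{3P}=1$. Along a subsequence, $P'$ is fixed and
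\[
V_n\rightharpoonup\bar V,\qquad a_nV_n\rightharpoonup\bar F,\qquad\nabla u_n\rightharpoonup\nabla u,\qquad a_n\nabla u_n\rightharpoonup g\qquad\text{in }L^2(3P).
\]
On compact subsets of $3P$, the mollified fields $\phi_{\kappa_n}*(V_n,a_nV_n)$ also converge weakly to $(\bar V,\bar F)$, and their gradients tend to zero. Hence $\bar V$ and $\bar F$ are constant. They satisfy $|\bar V-\mathrm{Id}|\le\frac12$ and $|\bar F|\le\sqrt L/\lambda$.

We apply the div-curl lemma to both sides of the identity $V_n\xi\cdot a_n\nabla u_n=a_nV_n\xi\cdot\nabla u_n$, and to $V_n\xi\cdot a_nV_n\xi$. This gives
\[
\bar V\xi\cdot g=\bar F\xi\cdot\nabla u,\qquad\bar V\xi\cdot\bar F\xi\ge\lambda|\bar V\xi|^2 .
\]
So $g=\bar a\nabla u$, where the constant matrix $\bar a:=(\bar F\bar V^{-1})^*$ is elliptic, with bounds depending only on $\lambda$ and $L$. Since $\nabla\cdot g=0$, we get $|\nabla^2u|\lesssim_L1$ in $2P$.

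Choose $\xi$ such that $\bar V\xi$ is the value of $\nabla u$ at the center of $P'$. Write $\nabla u_n-V_n\xi=\nabla w_n$, where $w_n$ is a solution with mean zero on $4P'$. By Rellich's theorem, $w_n\to w$ in $L^2(4P')$, and $|\nabla w|\lesssim_L2^{-j}$ in $4P'$. The inequalities of Caccioppoli and Poincar\'e yield
\[
\limsup_n\,[\nabla w_n]_{3P'}\lesssim2^j[w]_{4P'}\lesssim_L2^{-j}.
\]
The constants do not depend on $j$. For $j=j(d,m,\lambda,L)$ large, this is a contradiction.
\end{proof}

\subsection{A stopping time argument}

\noindent
\textbf{Proof of Theorem \ref{thm:max}.}
The second assertion follows from \eqref{max} by stationarity and monotone convergence. To prove \eqref{max}, we may assume $\ell(Q_0)=R$, and by Lemma \ref{lem:sym} we may assume $a=a^*$. Fix $n\ge1$. Let $\cD$ be the family of dyadic subcubes of $Q_0$ of side at least $2^{-n}R$. Cubes of side exactly $2^{-n}R$ are called \emph{terminal}. No constant below depends on $n$.

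\medskip\noindent
\textbf{Step 1.} Local correctors. For $Q\in\cD$, let $V_Q\xi$ be the gradient of the solution in $Q$ with boundary values $x\mapsto\xi x$. We extend $V_Q$ by zero. Then
\[
\fint_QV_Q=\mathrm{Id},\qquad
\lambda\int|V_Q|^2\le E(Q):=\int_Q\operatorname{tr}(V_Q^*aV_Q)\lesssim|Q| .
\]
Let $\cP\subset\cD$ be a partition of $Q$. The solutions in the cubes $P\in\cP$ glue together to an $H^1(Q)$ function with boundary values $\xi x$. Its difference with the solution in $Q$ is orthogonal to the latter for the energy scalar product. Therefore
\begin{equation}\label{pyth}
\lambda\sum_{P\in\cP}\int_P|V_P-V_Q|^2\le\sum_{P\in\cP}E(P)-E(Q).
\end{equation}

\noindent
\textbf{Step 2.} The stopping cubes. For a non-terminal $Q\in\cD$, let $\cP(Q)$ consist of the maximal cubes $P\in\cD$, $P\subsetneq Q$, which satisfy at least one of the conditions
\[
\text{(a)}\ \fint_P|V_P-V_Q|^2>\frac14,\qquad
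\text{(b)}\ \fint_{3P}|V_Q|^2>L,\qquad
\text{(c)}\ P\text{ is terminal}.
\]
This is a partition of $Q$. By the weak type $(1,1)$ of $\cM$, we can fix $L=L(d,m,\lambda)$ such that the cubes of $\cP(Q)$ satisfying (b) have total measure at most $|Q|/2$. By \eqref{pyth}, those satisfying (a) have total measure at most
\begin{equation}\label{drop}
\frac4\lambda\Big(\sum_{P\in\cP(Q)}E(P)-E(Q)\Big).
\end{equation}

Let $\cT$ be the smallest family that contains $Q_0$, and contains $\cP(Q)$ for each of its non-terminal members $Q$. The sum of \eqref{drop} over these $Q$ telescopes. It is at most $\frac4\lambda\sum_{P\text{ terminal}}E(P)\lesssim|Q_0|$. The terminal cubes have total measure $|Q_0|$. Hence $\sum_{\cT}|Q|\le C|Q_0|+\frac12\sum_{\cT}|Q|$. As the sum is finite,
\begin{equation}\label{packT}
\sum_{Q\in\cT}|Q|\lesssim|Q_0| .
\end{equation}

\noindent
\textbf{Step 3.} Good and bad cubes. Let $j$ and $\kappa$ be given by Lemma \ref{lem:decay}. For $P\in\cD$, let $\hat P$ be the smallest cube of $\cT$ that contains $P$. We call $P$ \emph{good} if $P\notin\cT$, $3P\subset\hat P$, and the third inequality of \eqref{good} holds with $V=V_{\hat P}$. Otherwise $P$ is \emph{bad}. A good cube satisfies neither (a) nor (b) with $Q=\hat P$. Since $\fint_PV_P=\mathrm{Id}$, it satisfies all hypotheses of Lemma \ref{lem:decay} with $V=V_{\hat P}$.

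Fix $Q\in\cT$. The dyadic cubes $P\subset Q$ with $3P\not\subset Q$ touch $\partial Q$, so the sum of their measures is $\lesssim|Q|$. For the cubes $P\subset Q$ that violate the third inequality of \eqref{good} with $V=V_Q$, the sum of the measures is at most
\[
\kappa^{-2}\sum_{r\in2^{\mathbb Z}R}r^2\int_{\R^d}|\nabla\phi_{\kappa r}*(V_Q,aV_Q)|^2\lesssim\kappa^{-4}\int|V_Q|^2\lesssim|Q| ,
\]
by Plancherel's theorem. Together with \eqref{packT}, this gives
\begin{equation}\label{packB}
\sum_{P\text{ bad}}|P|\lesssim|Q_0| .
\end{equation}

\noindent
\textbf{Step 4.} Iteration along good cubes. Let $P'\subset P$ be cubes of $\cD$, and suppose that every dyadic $P''$ with $P'\subsetneq P''\subset P$ is good. We claim that every solution $u$ in $3P$ satisfies
\begin{equation}\label{chain}
[\nabla u]_{3P'}\lesssim[\nabla u]_{3P}.
\end{equation}
We may assume $P'\ne P$ and $[\nabla u]_{3P}=1$. None of the cubes $P''$ belongs to $\cT$, so they all have $\hat P''=\hat P$. Put $V:=V_{\hat P}$. Let $P=P_0\supset\dots\supset P_J\supsetneq P'$ be dyadic, with $\ell(P_i)=2^{-ij}\ell(P)$ and $J$ maximal.

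Start from $\xi_0=0$ and apply Lemma \ref{lem:decay} successively to $\nabla u-V\xi_i$ on $P_i$. We obtain $\xi_1,\dots,\xi_J$ with $[\nabla u-V\xi_i]_{3P_i}\le2^{-i}$. By the second inequality of \eqref{good} on $P_{i+1}$,
\[
|\xi_{i+1}-\xi_i|\le2\Big|\fint_{P_{i+1}}V(\xi_{i+1}-\xi_i)\Big|\lesssim2^{-i}.
\]
Hence $|\xi_J|\lesssim1$, and the first inequality of \eqref{good} gives $[\nabla u]_{3P_J}\lesssim1$. Since $\ell(P')\ge2^{-j}\ell(P_J)$, the claim follows.

\medskip\noindent
\textbf{Step 5.} Conclusion. With $h_P$ from Corollary \ref{cor:one}, put $h:=1+\sum_{P\text{ bad}}h_P\mathbf 1_P$. By \eqref{packB}, $\fint_{Q_0}h\lesssim1$. Let $x\in P'\subset P$ with $P',P\in\cD$, and let $u$ be a solution in $3P$. Then
\begin{equation}\label{dyadic}
[\nabla u]^2_{3P'}\lesssim h(x)\,[\nabla u]_{3P}^2 .
\end{equation}
Indeed, if there is no bad cube $P''$ with $P'\subsetneq P''\subset P$, this is \eqref{chain}. Otherwise let $P''$ be the largest one. Then \eqref{chain} takes us from $P$ to $P''$. Since $3P'\subset2P''$, Corollary \ref{cor:one} takes us from $P''$ to $P'$.

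Now let $x\in Q_0$ and $2^{-n}R\le r\le\rho\le R$. Choose dyadic cubes $P',P\ni x$ with $r\le\ell(P')<2r$, $\ell(P)\sim\rho$ and $3P\subset B_\rho(x)$. Then $B_r(x)\subset3P'$. Either $P'\subset P$ and \eqref{dyadic} applies, or $\rho\lesssim r$. In both cases $[\nabla u]^2_{B_r(x)}\lesssim h(x)[\nabla u]^2_{B_\rho(x)}$ for every solution $u$ in $B_\rho(x)$. This proves \eqref{max} with the supremum in $W_R$ restricted to $r\ge2^{-n}R$. We let $n\to\infty$ and use monotone convergence.
\qed

\section{Annealed estimates near the boundary}\label{sec:4}

In this section $a=a^*$, the ensemble is stationary, and $\Omega$ is a half-space or a bounded Lipschitz domain. Let $\cB$ be the family of standard dyadic cubes $P$ with $3P\cap\partial\Omega\ne\emptyset$. For $P\in\cB$ and $x\in P\cap\Omega$, define
\[
K_P(a;x):=\sup\frac{[\nabla u]^2_{B_r(x)}}{[\nabla u]^2_{2P}} .
\]
The supremum runs over $0<r<\min\{\delta(x),\ell(P)/2\}$ and over all solutions $u$ in $2P$ relative to $\Omega$. We put $K_P:=0$ outside $P\cap\Omega$. Every such solution satisfies
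\begin{equation}\label{ptwB}
|\nabla u|\le K_P^{1/2}\,[\nabla u]_{2P}\qquad\text{a.e. in }P .
\end{equation}
Since $\partial\Omega$ is Lipschitz, for $P\in\cB$ we have
\begin{equation}\label{layer}
\delta\lesssim\ell(P)\ \text{ on }P,\qquad|\{x\in P:\delta(x)<\tau\ell(P)\}|\lesssim\tau|P|\quad\text{for }\tau>0 .
\end{equation}

\begin{proposition}\label{P:bdry}
Let $P\in\cB$.
\begin{enumerate}
\item[(i)] If $\Omega$ is a half-space or a bounded $C^1$ domain, then for every $\varepsilon>0$ and $x\in P\cap\Omega$,
\begin{equation}\label{KC1}
\langle K_P(x)\rangle\lesssim_\varepsilon\big(\ell(P)/\delta(x)\big)^\varepsilon .
\end{equation}
\item[(ii)] If $\Omega$ is a bounded Lipschitz domain and $q_*$ is as in Theorem \ref{thm:lip}, then
\begin{equation}\label{KLip}
\fint_P\langle K_P\rangle^{\frac t2}\lesssim_t1\qquad\text{for }2\le t<q_* .
\end{equation}
\end{enumerate}
\end{proposition}

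By \eqref{layer}, in case (i) the estimate \eqref{KLip} holds with $q_*=\infty$. The proof of (i) iterates the following deterministic lemma.

\begin{lemma}\label{lem:flat}
For each $\varepsilon>0$ there are a dyadic number $\theta\le1/4$ and a number $M\in(0,1]$, depending only on $d,m,\lambda,\varepsilon$, with the following property. Let $a=a^*$, and let $Q$ be a cube with sides parallel to the axes. To the dyadic subcubes $Q'$ of $Q$ of side $\theta\ell(Q)$ one can attach numbers $A(Q')\ge0$, with arithmetic mean at most $\theta^{-\varepsilon}$, such that
\[
[\nabla u]^2_{3Q'}\le A(Q')\,[\nabla u]^2_{3Q}
\]
for every $G\in\cG_M$ with $\partial G\cap\overline Q\ne\emptyset$ and every solution $u$ in $3Q$ relative to $G$.
\end{lemma}

\begin{proof}
Let $\ell(Q)=1$ and $D:=\frac52Q$. Let $N\ge8$ be an integer to be fixed, and put $M:=1/(2dN)$. Consider the nested half-spaces $U_i:=\{x_d>i/N\}$, $i\in\mathbb Z$, whose boundaries meet $D$. There are $\lesssim N$ of them. Let $k$ be the function that Lemma \ref{lem:nest} provides for this family, with $\alpha=\frac32$ and $\beta=\frac52$.

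Let $G$ and $u$ be as in the statement, with $[\nabla u]_{3Q}=1$, and let $z\in\partial G\cap\overline Q$. Over the base of $3Q$, the height of $\partial G$ differs from $z_d$ by at most $1/N$. Choose $i$ with $z_d+1/N\le i/N<z_d+2/N$. Then $U_i\cap D\subset G$, and $u=0$ in $D\cap\{x_d<(i-3)/N\}$.

Let $\chi=\chi(x_d)$ be $0$ below $i/N$, be $1$ above $(i+1)/N$, and be affine in between. In $D$, the function $u-\chi u$ vanishes outside the strip $\Sigma:=D\cap\{i-3<Nx_d<i+1\}$. By Poincar\'e's inequality in the variable $x_d$, H\"older's inequality and \eqref{RH},
\[
\int_D|\nabla(u-\chi u)|^2\lesssim\int_\Sigma|\nabla u|^2\lesssim N^{-\sigma},\qquad\sigma:=\frac\eta{2+\eta}.
\]
Let $\tilde u\in\chi u+H_0^1(U_i\cap D)$ be the solution in $D$ relative to $U_i$. Since $u$ also solves the equation in $U_i\cap D$, the energy estimate for $\tilde u-\chi u$ gives $\int_D|\nabla(u-\tilde u)|^2\lesssim N^{-\sigma}$. Moreover, $\tilde u$ vanishes on the part of $D$ below $Q$. Hence $|\nabla\tilde u|^2\lesssim k$ a.e. in $\frac32Q$, and this cube contains every $3Q'$.

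We may therefore take
\[
A(Q'):=C\fint_{3Q'}k+C\theta^{-d}N^{-\sigma},\qquad N:=\lceil\theta^{-d/\sigma}\rceil .
\]
The mean of these numbers is $\lesssim\log^{2d}(1/\theta)$. It is at most $\theta^{-\varepsilon}$ if $\theta$ is small enough.
\end{proof}

\noindent
\textbf{Proof of Proposition \ref{P:bdry}.}
The proof has three steps.

\medskip\noindent
\textbf{Step 1.} Reduction. We may assume that $P$ meets $\Omega$. If $\ell(P)>2\operatorname{diam}\Omega$, then $\overline\Omega\subset2P$ and $K_P=0$. So let $\ell(P)\le2\operatorname{diam}\Omega$. In case (i) let $M$ be given by Lemma \ref{lem:flat}. In case (ii) let $M$ be the Lipschitz constant of $\Omega$.

Choose $R=c\,\ell(P)$, with $c=c(\Omega,M)>0$ so small that the following holds for each $x_0\in\partial\Omega$ with $\operatorname{dist}(x_0,P)\le R$. The ball $B_{2dR}(x_0)$ lies in $2P$, and after a rotation $\Omega$ coincides in this ball with some $G\in\cG_M$. Rotations and translations preserve \eqref{a:1} and stationarity. So we may work in coordinates in which $x_0=0$ and no rotation is needed.

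If $\delta(x)\gtrsim R$, then $K_P(x)\lesssim W(x)^2$, and Theorem \ref{thm:max} gives $\langle K_P(x)\rangle\lesssim1$. It remains to treat points where $\delta=\delta(x)$ is at most a small multiple of $R$. For these points,
\begin{equation}\label{split}
K_P(x)\le W_\delta(x)^2\,\sup_u\frac{[\nabla u]^2_{B_\delta(x)}}{[\nabla u]^2_{2P}} .
\end{equation}

\noindent
\textbf{Step 2.} Arguments for \eqref{KC1}. Let $x_0=0$ be a boundary point nearest to $x$. Put $Q_0:=[0,R)^d$, and let $n\ge0$ be maximal with $\theta^nR\ge2\delta$. Fix a coefficient field $a$. For $z\in Q_0$, let $Q_0\supset Q_1(z)\supset\dots\supset Q_n(z)$ be the dyadic subcubes of sides $\theta^iR$ that contain $z$.

Let $u$ be a solution for $a^z$ in $2P$ relative to $\Omega$. Then $u(\cdot-z)$ is a solution for $a$ in $3Q_0$ relative to $G+z$. The domain $G+z$ belongs to $\cG_M$, and its boundary contains $z$. So Lemma \ref{lem:flat} applies to each of the cubes $Q_0,\dots,Q_{n-1}(z)$. Since $B_\delta(x+z)\subset3Q_n(z)$, we deduce from \eqref{split} that
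\[
K_P(a^z;x)\lesssim W_\delta(a;x+z)^2\prod_{i=1}^nA(Q_i(z)).
\]

We average over $z\in Q_0$, beginning with the smallest cubes. On each cube of side $\theta^nR$ the product is constant, and the first factor has mean $\lesssim1$ by \eqref{max}. Each further generation costs at most a factor $\theta^{-\varepsilon}$. Thus, for every $a$,
\[
\fint_{Q_0}K_P(a^z;x)\,dz\lesssim\theta^{-n\varepsilon}\le(R/\delta)^\varepsilon .
\]
By stationarity, the expectation of the left-hand side is $\langle K_P(x)\rangle$.

\medskip\noindent
\textbf{Step 3.} Arguments for \eqref{KLip}. Let $Q$ be the cube of side $R$ centered at $x_0=0$. For $r$ at most a small multiple of $R$, put
\[
S_r:=\{x\in P\cap\Omega\cap\tfrac12Q:\ r\le\delta(x)<2r\},\qquad
\Sigma:=\{y\in Q:\ 0<y_d-\varphi(y')<4(1+M)r\},
\]
where $\varphi$ is the function defining $G$. Then $B_{\delta(x)}(x)\subset\Sigma$ for $x\in S_r$. Let $H(a;\cdot)$ be the supremum of $|\nabla u|^2/[\nabla u]_{3Q}^2$ over a countable dense set of solutions $u$ in $3Q$ relative to $G$. Up to null sets, $H$ does not depend on the choice of this set. Define
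\[
X(a):=\int_\Sigma H(a;y)\,dy,\qquad X^*(a):=\sup_{z\in[-r,r]^d}X(a^z).
\]
Both functions are lower semicontinuous. We claim that
\begin{equation}\label{Xstar}
\langle X^*\rangle\lesssim_\varepsilon R^d\,(r/R)^{1-\varepsilon}.
\end{equation}

Take arbitrary points $z_i\in iC_1re_d+[-r,r]^d$, $i=1,\dots,N$. Here $N\sim R/r$ is chosen so that these boxes lie in $\frac12Q$. If $C_1=C_1(d,M)$ is large, the domains $G+z_i$ are nested, and the sets $\Sigma+z_i$ are disjoint subsets of $\frac32Q$. Let $k$ be given by Lemma \ref{lem:nest} for these domains, with $\alpha=\frac32$ and $\beta=\frac52$. A solution for $a^{z_i}$ in $3Q$ relative to $G$ translates into a solution for $a$ in $\frac52Q$ relative to $G+z_i$. Hence $H(a^{z_i};y)\lesssim k(y+z_i)$ for a.e. $y\in\Sigma$, and
\[
\sum_{i=1}^NX(a^{z_i})\lesssim\int_{\frac32Q}k\lesssim R^d\log^{2d}(2N).
\]
Taking the supremum over the $z_i$ and then the expectation, we get $N\langle X^*\rangle\lesssim R^d\log^{2d}(2N)$. This proves \eqref{Xstar}.

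By \eqref{split}, for $x\in S_r$ we have
\[
K_P(x)\lesssim W_{2r}(x)^2\,r^{-d}\int_{\Sigma\cap B_{2r}(x)}H .
\]
Fubini's theorem and \eqref{max} give $\int_{S_r}K_P\lesssim X$. Stationarity and \eqref{max} give
\[
\langle W_{2r}(x)^2X\rangle=\Big\langle\fint_{[-r,r]^d}W_{2r}(a;x+z)^2X(a^z)\,dz\Big\rangle\lesssim\langle X^*\rangle .
\]
With $\gamma:=d-1$, we conclude from \eqref{Xstar} that
\begin{equation}\label{two}
\int_{S_r}\langle K_P\rangle\lesssim R^d\,(r/R)^{1-\varepsilon},\qquad\sup_{S_r}\,\langle K_P\rangle\lesssim(R/r)^{\gamma+\varepsilon}.
\end{equation}
If $m=1$, the boundary H\"older estimate of De Giorgi and Nash and Caccioppoli's inequality bound the supremum in \eqref{split} by $C(R/r)^{2-2\alpha}$, for some $\alpha=\alpha(d,\lambda,M)\in(0,1)$. In this case \eqref{two} also holds with $\gamma:=2-2\alpha$.

From \eqref{two} we get
\[
\int_{S_r}\langle K_P\rangle^{\frac t2}\lesssim R^d\,(r/R)^{1-\varepsilon-(\gamma+\varepsilon)(\frac t2-1)} .
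\]
The exponent is positive if $t<q_*:=2+2/\gamma$ and $\varepsilon$ is small. This $q_*$ equals $2d/(d-1)$ for $\gamma=d-1$, and it exceeds $3$ for $\gamma=2-2\alpha$. We obtain \eqref{KLip} by summing over dyadic $r$ and over a bounded number of cubes $Q$.
\qed

\section{Annealed Calder\'on-Zygmund estimates}\label{sec:5}

In this section the ensemble and $\Omega$ are as in Theorem \ref{thm:1} or as in Theorem \ref{thm:lip}. In the first case we put $q_*:=\infty$, and $\cB:=\emptyset$ if $\Omega=\R^d$. By truncation, the $L^2$-continuity of $T$ and Fatou's lemma, it is enough to prove each estimate for $f$ with bounded support.

\subsection{Sparse domination}

A family $\cS$ of cubes is \emph{sparse} if there are sets $E_P\subset P$, $P\in\cS$, with $|E_P|\ge|P|/2$ and $\sum\mathbf 1_{E_P}\lesssim1$. By \eqref{layer}, $\cB$ is sparse: take $E_P=\{x\in P:\delta(x)\ge c\,\ell(P)\}$ with $c$ small.

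Let $\cS$ be sparse, let $1<t\le\infty$, and let $w_P\ge0$ be functions with $[w_P]_{t,P}\lesssim1$. For all $F,g\ge0$, H\"older's inequality gives
\begin{equation}\label{sparse}
\sum_{P\in\cS}\big(\inf_PF\big)\int_Pw_P\,g\lesssim\sum_{P\in\cS}|E_P|\inf_P\big(F\,\cM_{t'}g\big)\lesssim\int_{\R^d}F\,\cM_{t'}g .
\end{equation}

The next lemma is deterministic. Its proof follows the recursive scheme of \cite{Le,BFP}.

\begin{lemma}\label{lem:sparse}
Let $1<s\le2$, and let $b$ be a measurable function with $|b|\le1$. Suppose that the operator $Sf:=T(bf)$ satisfies $\|Sf\|_{L^s}\le C_0\|f\|_{L^s}$ for $f\in L^2\cap L^s$. Let $f\in L^2$ be supported in $Q_0:=[-2^n,2^n)^d$. Then there are a sparse family $\cS$ of standard dyadic cubes, and solutions $u_P$ in $3P$ relative to $\Omega$, such that
\begin{equation}\label{dom}
|Sf|\lesssim\cM_sf+\sum_{P\in\cS}|\nabla u_P|\mathbf 1_P\quad\text{a.e. in }Q_0,
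\qquad[\nabla u_P]_{2+\eta,2P}\lesssim\inf_P\cM_sf .
\end{equation}
The constants depend on $b$ only through $C_0$, and they do not depend on $n$.
\end{lemma}

\begin{proof}
For a dyadic subcube $Q$ of $Q_0$, write $f_Q:=f\mathbf 1_{3Q}$. The \emph{successors} of $Q$ are the maximal dyadic cubes $P\subset Q$ with
\[
\big[\,|f_Q|+|Sf_Q|\,\big]_{s,3P}>C_1[f]_{s,3Q}.
\]
We fix $C_1=C_1(d,C_0)$ so large that $Q$ itself does not satisfy this inequality and that, by the weak type $(1,1)$ of $\cM$, the successors cover at most half of $Q$. On the remaining set $E_Q$ we have $|Sf_Q|\le C_1[f]_{s,3Q}\le C_1\cM_sf$ a.e.

Let $P$ be a successor of $Q$. By maximality, $[\,|f_Q|+|Sf_Q|\,]_{s,3P}\lesssim[f]_{s,3Q}$. Write
\begin{equation}\label{tele}
Sf_Q=Sf_P+\nabla u_P,\qquad\nabla u_P:=S(f_Q-f_P).
\end{equation}
Since $f_Q-f_P$ vanishes in $3P$, the function $u_P$ is a solution in $3P$ relative to $\Omega$. By \eqref{RH},
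\[
[\nabla u_P]_{2+\eta,2P}\lesssim[\nabla u_P]_{s,3P}\le[Sf_Q]_{s,3P}+C_0[f]_{s,3P}\lesssim[f]_{s,3Q}\le\inf_P\cM_sf .
\]

Let $\cS$ consist of the successors of $Q_0$, their successors, and so on. The sets $E_P$ are disjoint, so $\cS$ is sparse. Almost every point of $Q_0$ lies in $E_Q$ for some $Q\in\cS\cup\{Q_0\}$. At such a point we apply \eqref{tele} along the finite chain of successors from $Q_0$ to $Q$. This gives \eqref{dom}.
\end{proof}

We will use \eqref{dom} only to derive integral inequalities in which neither $\cS$ nor $u_P$ appears. So the dependence of $\cS$ on the realization is irrelevant, and we may let $n\to\infty$.

\subsection{Endpoint estimates and interpolation}

\begin{proposition}\label{P:end}
We have
\begin{align}
\|Tf\|_{q,r}&\lesssim\|f\|_{q,r}&&\text{for }2-\eta<q,r<2+\eta,\label{end1}\\
\|Tf\|_{q,p}&\lesssim\|f\|_{q,r}&&\text{for }2<q<q_*,\quad2<r<\infty,\quad\tfrac1p=\tfrac1r+\tfrac12 .\label{end2}
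\end{align}
\end{proposition}

\begin{proof}
\textbf{Step 1.} Arguments for \eqref{end1}, which is the known perturbative estimate. Use Lemma \ref{lem:sparse} with $b=1$ and $s=2-\eta$, and \eqref{sparse} with $t=2+\eta$. For every realization and every $g\ge0$ we obtain $\int|Tf|g\lesssim\int\cM_sf\,\cM_{t'}g$. Now let $g$ be random and take expectations. By \eqref{FS}, the right-hand side is then $\lesssim\|f\|_{q,r}\|g\|_{q',r'}$. Duality gives \eqref{end1}.

\medskip\noindent
\textbf{Step 2.} A pointwise bound. Use Lemma \ref{lem:sparse} with $b=1$ and $s=2$. If $P\in\cS\setminus\cB$, then either $3P\subset\Omega$ and \eqref{ptw} applies to $u_P$, or $u_P=0$ in $3P$. If $P\in\cB$, we use \eqref{ptwB}. Hence, a.e. in $Q_0$,
\[
|Tf|\le CW\Big(\cM_2f+\sum_{P\in\cS}\mathbf 1_P\inf_P\cM_2f\Big)+F_2,
\qquad F_2:=C\sum_{P\in\cB}K_P^{1/2}\inf_P\cM_2f .
\]
The function $F_2$ does not involve $\cS$. Put $F_1:=W^{-1}(|Tf|-F_2)_+$, so that $|Tf|\le WF_1+F_2$.

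\medskip\noindent
\textbf{Step 3.} Arguments for \eqref{end2}. By Step 2 and \eqref{sparse} with $t=\infty$, we have $\int F_1g\lesssim\int\cM_2f\,\cM g$ for all $g\ge0$. As in Step 1, this gives $\|F_1\|_{q,r}\lesssim\|f\|_{q,r}$. H\"older's inequality in probability and Theorem \ref{thm:max} then yield $\|WF_1\|_{q,p}\lesssim\|f\|_{q,r}$.

To estimate $F_2$, put $F:=\langle(\cM_2f)^r\rangle^{1/r}$. By \eqref{FS}, $\|F\|_{L^q}\lesssim\|f\|_{q,r}$. The inequalities of Minkowski and H\"older in probability give
\[
\langle F_2^p\rangle^{\frac1p}\lesssim\sum_{P\in\cB}\langle K_P\rangle^{\frac12}\inf_PF .
\]
Fix $t\in(q,q_*)$. By \eqref{KLip}, we may apply \eqref{sparse} to the family $\cB$ with $w_P=\langle K_P\rangle^{1/2}$. For deterministic $g\ge0$ we get
\[
\int\langle F_2^p\rangle^{\frac1p}g\lesssim\int F\,\cM_{t'}g\lesssim\|f\|_{q,r}\|g\|_{L^{q'}} .
\]
So $\|F_2\|_{q,p}\lesssim\|f\|_{q,r}$, and \eqref{end2} follows.
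\end{proof}

\noindent
\textbf{Proof of Theorems \ref{thm:1} and \ref{thm:lip}.}
For $q_*=\infty$, the conditions \eqref{range-lip} are those of Theorem \ref{thm:1}. So we can treat both theorems together. Put $D:=\frac12-\frac1{q_*}$.

Let $\mathcal K$ be the set of triples $(\alpha,\beta,\gamma)=(1/q,1/p,1/\bar p)\in(0,1)^3$ for which \eqref{A} holds uniformly over the admissible ensembles. By the Riesz-Thorin theorem for mixed norms \cite{BP}, $\mathcal K$ is convex. By duality, it is invariant under $(\alpha,\beta,\gamma)\mapsto(1-\alpha,1-\gamma,1-\beta)$. Thus, by Proposition \ref{P:end}, it contains the points
\begin{align}
&(\alpha_0,\gamma_0,\gamma_0)&&\text{with }(\alpha_0,\gamma_0)\text{ close to }(\tfrac12,\tfrac12),\label{K0}\\
&(\alpha_1,\gamma_1+\tfrac12,\gamma_1)&&\text{with }|\alpha_1-\tfrac12|<D\text{ and }0<\gamma_1<\tfrac12 .\label{K1}
\end{align}

Let $(\alpha,\beta,\gamma)$ correspond to exponents satisfying \eqref{range-lip}, and put $\vartheta:=|\alpha-\frac12|/D\in[0,1)$. Then $\gamma\le\frac12\le\beta$ and $\beta-\gamma\ge\vartheta/2$. By Jensen's inequality we may shrink the interval $[\gamma,\beta]$, keeping $\frac12$ in it, until $\beta-\gamma=\vartheta/2$. If $\vartheta=0$, we are left with the energy estimate. Otherwise
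\[
(\alpha,\beta,\gamma)=\vartheta\,(\alpha_1,\gamma_1+\tfrac12,\gamma_1)+(1-\vartheta)\,(\tfrac12,\tfrac12,\tfrac12)
\]
with $|\alpha_1-\frac12|=D$ and $0\le\gamma_1\le\frac12$. Move $(\alpha_1,\gamma_1)$ slightly, so that the first point has the form \eqref{K1}. Since $\vartheta<1$, the identity can be restored by moving the second point to a nearby point of the form \eqref{K0}. Hence $(\alpha,\beta,\gamma)\in\mathcal K$.

The estimate \eqref{A0} is the case $p=2$, $\bar p=\infty$.
\qed

\subsection{Weighted estimates}

\noindent
\textbf{Proof of Theorem \ref{thm:w}.}
The Muckenhoupt classes are open \cite[Chapter 7]{Du}. So we can fix $1<s<\min\{p,p',q,q'\}$ such that $\omega\in A_{q/s}$ and $\omega^{1-q'}\in A_{q'/s}$. Put $t:=2s'$. Then $t'<s<2$.

\medskip\noindent
\textbf{Step 1.} The random factor. Define
\[
\cW(x)^2:=W(a;x)^2+W(a^*;x)^2+\sum_{P\in\cB}\Big(\frac{\delta(x)}{\ell(P)}\Big)^{\frac1t}K_P(x).
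\]
The cubes that contribute at $x$ have distinct dyadic side lengths $\ell(P)\gtrsim\delta(x)$. So Theorem \ref{thm:max} and \eqref{KC1} with $\varepsilon=1/(2t)$ give $\langle\cW(x)^2\rangle\lesssim1$. If $\Omega=\R^d$, the sum is empty and $\cW$ is stationary.

Put $w_P:=(\ell(P)/\delta)^{1/(2t)}$ for $P\in\cB$, and $w_P:=1$ for the other standard dyadic cubes. By \eqref{layer}, $[w_P]_{t,P}\lesssim1$. By \eqref{ptw} and \eqref{ptwB}, every solution $v$ in $3P$ relative to $\Omega$ satisfies
\begin{equation}\label{wP}
\cW^{-1}|\nabla v|\lesssim w_P\,[\nabla v]_{2P}\qquad\text{a.e. in }P .
\end{equation}

\noindent
\textbf{Step 2.} The factor on one side. Fix a realization for which $\cW<\infty$ a.e. Lemma \ref{lem:sparse}, with $b=1$ and exponent $2$, together with \eqref{wP} and \eqref{sparse}, gives
\[
\int\cW^{-1}|Tf|\,g\lesssim\int\cM_2f\,\cM_{t'}g\lesssim\|f\|_{L^{s'}}\|g\|_{L^s}.
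\]
So $\cW^{-1}T$ is bounded on $L^{s'}$. The same holds for $\cW^{-1}T^*$, because $\cW$ does not change when $a$ is replaced by $a^*$. By duality, $f\mapsto T(\cW^{-1}f)$ is bounded on $L^s$, with a deterministic bound.

\medskip\noindent
\textbf{Step 3.} The factor on both sides. We can now use Lemma \ref{lem:sparse} with $b=\cW^{-1}$ and exponent $s$. By \eqref{wP} and \eqref{sparse},
\[
\int\cW^{-1}|T(\cW^{-1}h)|\,g\lesssim\int\cM_sh\,\cM_sg
\]
for all $g\ge0$ and all $h\in L^2$ with bounded support. Take $h=\cW f\,\mathbf 1_{\{|x|+\cW<n\}}$ and let $n\to\infty$. We obtain, almost surely,
\[
\int\cW^{-1}|\nabla u|\,g\lesssim\int\cM_s(\cW f)\,\cM_sg .
\]
The operator $\cM_s$ is bounded on $L^q(\omega)$ and on $L^{q'}(\omega^{1-q'})$. This gives the first estimate in \eqref{B}. Taking expectations and using \eqref{FS} gives the second. Finally, with $p=2$, H\"older's inequality in probability yields
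\[
\|\nabla u\|_{q,1,\omega}\lesssim\|\cW^{-1}\nabla u\|_{q,2,\omega}\lesssim\|\cW f\|_{q,2,\omega}\lesssim\|f\|_{q,\infty,\omega}.
\]
This completes the proof.
\qed

\section{Resolvent estimates}\label{sec:6}

We use Agmon's device of adding a variable. The new coefficients are constant in that variable, so they are not mixing. Theorem \ref{thm:1} applies nevertheless.

\medskip\noindent
\textbf{Proof of Corollary \ref{cor:res}.}
Write $\mu=\kappa^2e^{2i\vartheta}$ with $\kappa>0$ and $|\vartheta|<(\pi-\theta)/2$. For $(x,t)\in\R^{d+1}$, put
\[
\mathbf a:=\operatorname{diag}(e^{-i\vartheta}a(x),e^{i\vartheta}),\qquad U:=e^{i\kappa t}u(x),\qquad F:=e^{i\kappa t-i\vartheta}\Big(f(x),\frac{g(x)}{i\kappa}\Big).
\]
Then $-\nabla\cdot\mathbf a\nabla U=\nabla\cdot F$. Regarded as a real system, $\mathbf a$ is stationary and satisfies \eqref{a:1} with the constant $\lambda\sin(\theta/2)$. Let $\mathbf T$ be its solution operator on $\R^{d+1}$.

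Let $\zeta\ne0$ be a Schwartz function on $\R$ whose Fourier transform is supported in $(-1,1)$. Put $\zeta_L(t):=\zeta(t/L)$ for $L>2/\kappa$. Then
\[
-\nabla\cdot\mathbf a\nabla(\zeta_LU)=\nabla\cdot(\zeta_LF)+R_L,\qquad
R_L:=-\zeta_L'F_{d+1}-e^{i\vartheta}(2\zeta_L'\partial_tU+\zeta_L''U).
\]
We have $\|R_L\|_{2,2}=O(L^{-1/2})$, and the frequencies of $R_L$ in $t$ exceed $\kappa/2$. So $R_L$ is the $t$-derivative of a field of norm $O(L^{-1/2})$. By the energy estimate,
\[
\big\|\mathbf T(\zeta_LF)-\zeta_Le^{i\kappa t}(\nabla u,i\kappa u)\big\|_{2,2}=O(L^{-1/2}).
\]
Hence, along a sequence $L\to\infty$, the function $|\mathbf T(\zeta_LF)|(x,L\tau)$ converges to $|\zeta(\tau)|\,|(\nabla u,\kappa u)(x)|$ for a.e. $(x,\tau)$, almost surely. We apply Theorem \ref{thm:1} to $\mathbf T(\zeta_LF)$, substitute $t=L\tau$, and use Fatou's lemma. This gives $\|(\nabla u,\kappa u)\|_{q,p}\lesssim\|(f,g/\kappa)\|_{q,\bar p}$, which is the assertion.
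\qed

\section{Optimality}\label{sec:7}

We make two classical singular solutions periodic: that of Meyers \cite{Me}, and that of Kenig, Koch, Pipher and Toro \cite{KKPT}.

\medskip\noindent
\textbf{Proof of Theorem \ref{thm:sharp}.}
By duality, \eqref{A} holds for $a$ with the exponents $(q,p,\bar p)$ if and only if it holds for $a^*$ with $(q',\bar p\,',p')$. So in (i) we may assume that $p>2$ or $1/p-1/\bar p<1/2-1/q$. In (ii) we may assume that $1/p-1/\bar p<1-2/q$. Write $\rho(x):=(x_1^2+x_2^2)^{1/2}$, and let $\alpha\in(0,1)$ be small.

\medskip\noindent
\textbf{Step 1.} The singular solutions. For (i), after a translation and a dilation, we may assume $B_2\subset\Omega$. For $\rho<1$, let $a_0$ be the symmetric matrix with eigenvalue $\alpha^2$ in the direction $(-x_2,x_1,0,\dots,0)$ and eigenvalue $1$ in the orthogonal directions. Let $a_0$ be the identity in the rest of $[-2,2)^2\times\R^{d-2}$, and extend it periodically. Then $u_0:=\rho^{\alpha-1}x_1$ is a solution in $B_1$.

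For (ii), we may assume $\Omega=\{x_2>0\}$. Put
\[
a_0:=\mathrm{Id}+\cot(\tfrac{\alpha\pi}2)\operatorname{sgn}(\sin x_1)\,(e_1\otimes e_2-e_2\otimes e_1),\qquad
u_0:=\operatorname{Im}\,(|x_1|+ix_2)^\alpha .
\]
The function $u_0$ vanishes on $\partial\Omega$ and is harmonic in $\Omega\setminus\{x_1=0\}$. On the two sides $x_1=0\pm$ of the interface,
\[
\partial_1u_0=\mp\alpha\rho^{\alpha-1}\cos\tfrac{\alpha\pi}2,\qquad\partial_2u_0=\alpha\rho^{\alpha-1}\sin\tfrac{\alpha\pi}2 .
\]
So the flux $e_1\cdot a_0\nabla u_0$ vanishes on both sides, and $u_0$ is a solution in $B_1$ relative to $\Omega$.

In both cases $|\nabla u_0|\sim_\alpha\rho^{\alpha-1}$. Moreover, $a_0\nabla u_0=\nabla^\perp\psi$ in $B_1\cap\Omega$ for a bounded function $\psi$, where $\nabla^\perp:=(-\partial_2,\partial_1,0,\dots,0)$. Let $\zeta\in C_0^\infty(B_1)$ equal $1$ on $B_{1/2}$. The field $f_0:=\psi\nabla^\perp\zeta-u_0a_0\nabla\zeta$ is bounded, and $a_0\nabla(\zeta u_0)+f_0=\nabla^\perp(\zeta\psi)$ is divergence-free in $\Omega$. Thus $\zeta u_0$ solves \eqref{pde:0} with coefficient $a_0$ and datum $f_0$.

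\medskip\noindent
\textbf{Step 2.} Random translates. In case (i), let $\nu:=2$ and let $z$ be uniformly distributed in $[-2,2)^2\times\{0\}$. In case (ii), let $\nu:=1$ and let $z$ be uniformly distributed in $[-\pi,\pi)\times\{0\}$. The ensemble $a:=a_0(\cdot-z)$ is stationary and ergodic. For $0<\varepsilon<1/8$, the functions
\[
f:=\mathbf 1_{\{|z|<\varepsilon\}}f_0(\cdot-z),\qquad u:=\mathbf 1_{\{|z|<\varepsilon\}}(\zeta u_0)(\cdot-z)
\]
satisfy \eqref{pde:0}, and $\|f\|_{q,\bar p}\lesssim\varepsilon^{\nu/\bar p}$.

Let $x\in\Omega\cap B_{1/4}$ with $\rho(x)<\varepsilon$. On the event $\{|z|<\varepsilon\}$ we have
\[
|\nabla u(x)|\sim\rho(x-z)^{\alpha-1}\gtrsim\varepsilon^{\alpha-1}.
\]
Hence $\|\nabla u\|_{q,p}\gtrsim\varepsilon^{\alpha-1+\nu/p+2/q}$. Letting $\varepsilon\to0$, we see that \eqref{A} forces
\[
\nu\Big(\frac1p-\frac1{\bar p}\Big)\ge1-\frac2q-\alpha .
\]
For small $\alpha$, this proves (ii). It also proves (i) when $1/p-1/\bar p<1/2-1/q$.

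Finally, let $p>2$ in case (i), and choose $\alpha$ with $(1-\alpha)p\ge2$. Then the $L^p_{\langle\cdot\rangle}$-norm of $\nabla u(x)$ is infinite at all the points $x$ above, while $\|f\|_{q,\infty}<\infty$. So \eqref{A} fails in this case too.
\qed

\end{document}
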